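\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ee}{\mathrm e}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\title{Glauber Dynamics for Sampling Colorings:\\ Rapid Mixing above $10\Delta/9$ via Truncated Hard-Core Models}
\author{Claude}
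\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $q\ge10\Delta/9$ colors suffice for the Glauber dynamics on proper $q$-colorings to have spectral gap $\Omega(1/n)$, and therefore mixing time $O(n^2\log q)$, on all $n$-vertex graphs of sufficiently large maximum degree $\Delta$.
The best previous threshold, due to Yang, was $(1+1/\ee)\Delta\approx1.368\Delta$.
On triangle-free graphs, and more generally on graphs with sparse neighborhoods, we reach $(1+\gamma)\Delta$ for every $\gamma>0$.
The proof plays two effects of triangles against each other.
A vertex typically has few available colors only if its neighborhood is dense, while a hard-core model tolerates large activities at exactly such vertices.
\end{abstract}

\section{Introduction}

How many colors are needed to sample a uniformly random proper coloring of a graph of maximum degree $\Delta$ in polynomial time?
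The standard candidate algorithm is the heat-bath \emph{Glauber dynamics}.
In each step it selects a random vertex and gives it a random color that none of its neighbors uses.
This chain is irreducible once $q\ge\Delta+2$, and it is expected to be fast in the whole of that range.

\begin{conjecture*}[\cite{Jer95}]
Whenever $q\ge\Delta+2$, the Glauber dynamics on the proper $q$-colorings of an $n$-vertex graph of maximum degree $\Delta$ has mixing time polynomial in $n$.
\end{conjecture*}

Coupling arguments gave the thresholds $2\Delta$~\cite{Jer95,SS97}, $11\Delta/6$~\cite{Vig00}, $(11/6-\varepsilon_0)\Delta$~\cite{CDMPP19} and $1.809\Delta$~\cite{CV25}.
Two recent papers use Bochner-type inequalities instead, and treat large $\Delta$.
Li and Oveis Gharan~\cite{LO26} obtained $1.7408\Delta$.
Yang~\cite{Yan26} then obtained $(1+1/\ee+\gamma)\Delta$ for every $\gamma>0$, by showing that each color class is governed by a hidden hard-core model.
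To our knowledge this is the best bound for general graphs.
Yang mentions that a finer analysis of the hidden models should lower the constant, but gives no further bound.

We reduce the excess over $\Delta$ from $0.368\Delta$ to $\Delta/9$.

\begin{theorem}\label{thm:main}
There are absolute constants $\Delta_0$ and $\kappa>0$ with the following property.
If $G$ has $n$ vertices and maximum degree at most $\Delta$, where $\Delta\ge\Delta_0$, and if $q\ge10\Delta/9$, then the Glauber dynamics for proper $q$-colorings of $G$ has spectral gap at least $\kappa/n$.
Consequently, it is within total variation distance $\varepsilon$ of uniform after $O\bigl(n(n\log q+\log(1/\varepsilon))\bigr)$ steps.
\end{theorem}

When neighborhoods are sparse, the same argument gives the conjectured leading constant.

\begin{theorem}\label{thm:sparse}
For every $\gamma\in(0,1]$ there are $\Delta_0(\gamma)$ and $\kappa_\gamma>0$ with the following property.
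Let $G$ have $n$ vertices and maximum degree at most $\Delta$, where $\Delta\ge\Delta_0(\gamma)$, and suppose that every neighborhood spans at most $\gamma\Delta^2/2$ edges.
If $q\ge(1+\gamma)\Delta$, then the Glauber dynamics has spectral gap at least $\kappa_\gamma/n$.
In particular, this holds for all triangle-free graphs.
\end{theorem}

In both theorems $\Delta$ and $q$ may depend on $n$.
The constant $10/9$ was chosen so that the calculation in Section~\ref{sec:profile} can be checked by hand.
We do not obtain $(1+o(1))\Delta$ on general graphs.

\subsection*{Related work}

\paragraph{Colorings of restricted graph classes.}
Rapid mixing with $(1+\gamma)\Delta$ colors and large $\Delta$ was known at girth at least $7$, by Jain, Mizgerd and Vigoda~\cite{JMV26} for the Metropolis chain, and at girth at least $5$, by Chen and Liu~\cite{CL26}.
Arguments specific to triangle-free graphs had reached about $1.763\Delta$; see~\cite{CF25}.
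Theorem~\ref{thm:sparse} needs no girth assumption.
Line graphs~\cite{WZZ24,Haq26} and sparse random graphs~\cite{LY26,Sch26} are also understood down to $1+o(1)$ times the maximum and the average degree, respectively.

\paragraph{Local uniformity.}
The observation that a vertex of a locally sparse graph usually has far more than $q-\Delta$ available colors entered the subject through the burn-in arguments of Dyer and Frieze~\cite{DF03}, Hayes~\cite{Hay03} and Molloy~\cite{Mol04}.
We need a version that holds on every graph and takes the form of a functional inequality.
Its proof uses a weighted form of Ginibre's lower bound on particle-number fluctuations~\cite{Gin67}.
Related variance bounds for the hard-core model are studied in~\cite{DST25,ZX26}.

\paragraph{The hard-core model beyond the degree bound.}
Weitz's recursion~\cite{Wei06} has been used to replace the maximum degree by the connective constant~\cite{SSSY17}, and by spectral radii of matrices attached to the graph~\cite{Eft22}.
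Our criterion is of this kind.
Square-root potentials for the recursion appear in~\cite{SSSY17,MP23}, and potentials were used to bound influences in~\cite{CLV20}.
To pass from spectral independence~\cite{ALO20} to a spectral gap we use the field dynamics of Chen, Feng, Yin and Zhang~\cite{CFYZ21}, in the localization form of Chen and Eldan~\cite{CE22}.

\section{Overview of the proof}

We start from the construction in~\cite{Yan26}.
Fix a color $c$ and give each vertex of color $c$ a random substitute color.
Given the resulting background coloring, the class of $c$ is a hard-core model whose activity at $v$ is about $1/|A_v|$, where $A_v$ is the set of colors available at $v$.
Yang bounds $|A_v|$ below by $q-\Delta$ and compares the activity with the tree threshold $\ee/\Delta$.
Both estimates can be tight, but for typical colorings they are tight on different graphs: the first on cliques and the second on trees.
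We replace them by two conditions on a deterministic \emph{profile} $\Lambda=(\Lambda_v)_{v\in V}$ of activity bounds.

\paragraph{Subcritical profiles.}
We arrange the hard-core recursion so that a step $v\to u$ is never followed by a step to a common neighbor of $v$ and $u$.
The branching at $u$ is then described by the \emph{complement} of the graph induced on $N(u)$.
If $\rho_u$ is the spectral radius of that complement, the condition $\Lambda_u\rho_u<\ee$, with uniform slack, gives a spectral gap (Lemma~\ref{lem:gap}).
We use a version with vertex weights, which lets a vertex pass its slack to its neighbors.

\paragraph{Certified profiles.}
A color is available at $v$ when its class misses $N(v)$.
We bound the probability of this event by an inequality between the partition function and the marginals of a hard-core model (Lemma~\ref{lem:logZ}).
The marginals sum to $1$ over the colors, so the outcome is a lower bound on $|A_v|$ in terms of the edges inside $N(v)$ and the activities there.
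A profile is \emph{certified} if these bounds reproduce $|A_v|\ge1/\Lambda_v$ at every vertex.

\paragraph{Truncation.}
In a large graph some vertices will violate this inequality.
We freeze a random part of the color class at such vertices, so that the hidden activities never exceed $\Lambda$.
It then remains to show that the frozen vertices carry a small part of the Dirichlet form, even for test functions concentrated on rare colorings.
This follows from Lemma~\ref{lem:uniform}.
With it, Yang's resolvent argument can be run on the truncated models (Lemma~\ref{lem:global}).

\paragraph{Balancing the two conditions.}
Begin with $\Lambda_v=9/\Delta$.
If subcriticality fails at $v$, the complement of $N(v)$ has a large eigenvalue.
We turn its eigenvector into a certificate that allows $\Lambda_v$ to be lowered.
Repeating this produces a profile with both properties (Lemma~\ref{lem:profile}).
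The constant $10/9$ enters only here.

\section{Preliminaries}

\subsection{Proper colorings}

Let $G=(V,E)$ have $n$ vertices and maximum degree at most $\Delta$, and let $q\ge\Delta+3$.
We write $N(v)$ and $N[v]$ for open and closed neighborhoods.
Let $\mu$ be the uniform distribution on the set $\Omega$ of proper $q$-colorings.
Norms and inner products of functions on $\Omega$ are those of $L^2(\mu)$.
Let $A_v(\sigma)$ be the set of colors that do not occur on $N(v)$, let $p_v=1/|A_v|$, and let $\sigma^{v\gets c}$ be $\sigma$ with $v$ recolored to $c$.

For $f\colon\Omega\to\mathbb R$, the vector $\nabla_vf(\sigma)\in\mathbb R^q$ has entry $f(\sigma^{v\gets c})-f(\sigma)$ at each $c\in A_v(\sigma)$, and entry $0$ elsewhere.
The operator $Q_vf=-p_v\sum_c(\nabla_vf)_c$ is an orthogonal projection, and
\begin{equation}\label{eq:grad}
(Q_vf)^2\le p_v|\nabla_vf|^2,\qquad \norm{Q_vf}^2=\tfrac12\E\bigl[p_v|\nabla_vf|^2\bigr].
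\end{equation}
With $L=\sum_vQ_v$, the Glauber dynamics is $P=\Id-L/n$.
Put
\[
\cE(f)=\ip f{Lf}=\sum_v\norm{Q_vf}^2,\qquad \cN(f)=\norm{Lf}^2+\cE(f).
\]
Since $P$ is irreducible and positive semidefinite and $|\Omega|\le q^n$, the spectral theorem and~\cite[Chapter~12]{LP17} give the following.

\begin{fact}\label{fact:bochner}
If $\norm{Lf}^2\ge\kappa\cE(f)$ for all $f$, then $P$ has spectral gap at least $\kappa/n$ and mixing time $O\bigl(\kappa^{-1}n(n\log q+\log(1/\varepsilon))\bigr)$.
\end{fact}

Following~\cite{Yan26}, let $L_c=\sum_vQ_{v,c}$, where
\[
Q_{v,c}f(\sigma)=\begin{cases}Q_vf(\sigma),&\sigma_v=c,\\-p_v(\sigma)\,(\nabla_vf(\sigma))_c,&\sigma_v\ne c.\end{cases}
\]
Thus $Q_{v,c}$ is the Laplacian of the recolorings of $v$ to or from $c$.
It is self-adjoint and positive semidefinite, and it commutes with $Q_{u,c}$ when $u\notin N(v)$.
For $u\ne v$ let
\[
\Theta_{uv}(f)=\E\Bigl[p_up_v\sum_{b,c}\bigl(f(\sigma)-f(\sigma^{u\gets b})-f(\sigma^{v\gets c})+f(\sigma^{u\gets b,\,v\gets c})\bigr)^2\Bigr],
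\]
where the sum is over the pairs $(b,c)$ for which all four colorings are proper.
Let $\Theta(f)=\sum_{u\ne v}\Theta_{uv}(f)$.
The next two estimates are the only results of~\cite{Yan26} that we use without proof.

\begin{lemma}[{\cite[Lemmas 7 and 13]{Yan26}}]\label{lem:yang}
For $\Delta\ge1$, $q\ge\Delta+3$ and every $f$,
\[
\sum_c\norm{L_cf}^2\le\Bigl(1+\frac2{q-\Delta}\Bigr)\norm{Lf}^2+\frac{50\Delta}{9(q-\Delta)^2}\cE(f),
\qquad
\Theta(f)\le16\norm{Lf}^2+\frac{38\Delta}{q-\Delta}\cE(f).
\]
\end{lemma}

\subsection{The hard-core model}

Given $U\subseteq V$ and activities $x_u\ge0$, the hard-core model $\nu$ gives each independent set $I\subseteq U$ the probability $Z^{-1}\prod_{u\in I}x_u$.
Vertices of activity $0$ are regarded as deleted.
We write $\pi_u=\nu(u\in I)$, use $I\pm u$ for adding or removing $u$, and put $\partial_ug(I)=g(I)-g(I-u)$.
We use the birth--death operator and its Dirichlet form,
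\begin{gather*}
Hg(I)=\sum_{u\in I}\partial_ug(I)+\sum_{u\in U:\,I\cap N[u]=\varnothing}x_u\bigl(g(I)-g(I+u)\bigr),\\
\cH(g)=\ip g{Hg}_\nu=\sum_u\E_\nu\bigl[\one_{u\in I}(\partial_ug)^2\bigr].
\end{gather*}
The operator $H$ is self-adjoint on $L^2(\nu)$.
Suppose that $\theta\Var_\nu(g)\le\cH(g)$ for all $g$, and let $a>0$.
Expanding in eigenfunctions shows that the resolvent $R=(\Id+aH)^{-1}$ satisfies
\begin{equation}\label{eq:resolvent}
\norm{Rg}_\nu\le\norm g_\nu,\qquad \norm{g-Rg}_\nu^2\le a\cH(g),\qquad \cH(Rg)\le(1+a\theta)^{-2}\cH(g).
\end{equation}

\section{Activity profiles}

\subsection{Subcritical and certified profiles}

A \emph{profile} is a vector $\Lambda\in(0,\infty)^V$.
Given weights $h\in[1,\infty)^V$, let $\rho_v(h)$ be the spectral radius of the symmetric nonnegative matrix
\[
K_v(u,w)=\frac{\one\{w\notin N[u]\}}{\sqrt{h_uh_w}},\qquad u,w\in N(v).
\]
We set $\rho_v(h)=0$ if $v$ is isolated.
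Always $\rho_v(h)\le\Delta$.

\begin{definition}
A profile is \emph{$\delta$-subcritical} if there is $h\in[1,1/\delta]^V$ such that, for all $v$,
\[
\Lambda_v\le\frac1{\delta\Delta}\qquad\text{and}\qquad\Lambda_vh_v\rho_v(h)\le(1-\delta)\ee.
\]
\end{definition}

Let $\ell(y)=(1+y)\log(1+y)/y$, with $\ell(0)=1$.
Then $y\ell'(y)=1-\log(1+y)/y$, so $\ell$ is increasing.
Also $\ell(y)\le1+y/2$.

\begin{definition}
A \emph{certificate} at $v$ consists of a number $m\in[0,2]$, a set $B\subseteq N(v)$, and numbers $\varphi_w\in(0,1]$ and $\omega_w>0$ for $w\in B$, such that
\[
y_w:=\varphi_w\Lambda_w\sum_{u\in B\cap N[w]}\frac{\omega_u}{\omega_w}
\quad\text{satisfies}\quad\ell(y_w)\le1+m\qquad(w\in B).
\]
Its \emph{value} is
\[
\ee^{-m}\Bigl[(1+m)(q-\deg v)+\sum_{w\in B}\varphi_w\bigl(1+m-\ell(y_w)\bigr)\Bigr].
\]
The profile is \emph{certified} if every $v$ has a certificate of value at least $1/\Lambda_v$.
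\end{definition}

The value is at most $q$.
If coordinates of $\Lambda$ are lowered, a certificate remains a certificate and its value does not decrease.
To measure by how much a coloring violates the profile at $v$, put
\[
s_v(\sigma)=\min\bigl\{1,\,(|A_v(\sigma)|-1)\Lambda_v\bigr\},\qquad D_v=1-s_v.
\]

\subsection{Four lemmas: Proof of Theorems~\ref{thm:main} and~\ref{thm:sparse}}

Throughout, $\delta\in(0,1)$ is fixed, and $C$ denotes constants that depend only on $\delta$.
The first lemma is proved in Section~\ref{sec:hardcore}.

\begin{lemma}\label{lem:gap}
There is $\theta=\theta(\delta)>0$ such that, if $\Lambda$ is $\delta$-subcritical, then every hard-core model on an induced subgraph of $G$ with activities $x_u\le\Lambda_u$ satisfies $\theta\Var_\nu(g)\le\cH(g)$ for all $g$.
\end{lemma}

The next two, proved in Sections~\ref{sec:uniform} and~\ref{sec:global}, assume that
\begin{equation}\label{eq:standing}
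\Delta\ge\max\{3,3/\delta\},\qquad(1+\delta)\Delta\le q\le3\Delta,\qquad\Lambda\text{ is certified and $\delta$-subcritical}.
\end{equation}

\begin{lemma}\label{lem:uniform}
Under~\eqref{eq:standing}, every vertex $v$ and every $g\colon\Omega\to\mathbb R$ satisfy
\[
\E[D_vg^2]\le C\Delta^{-1/12}\bigl(\norm g^2+\cE(g)\bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:global}
Under~\eqref{eq:standing}, every $f\colon\Omega\to\mathbb R$ satisfies
\[
\cE(f)\le C\sum_c\norm{L_cf}^2+C\Delta^{-1/24}\cN(f).
\]
\end{lemma}

The last one is proved in Section~\ref{sec:profile}.

\begin{lemma}\label{lem:profile}
If $q\ge10\Delta/9$, then $G$ has a certified $\frac1{400}$-subcritical profile.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\Delta$ is only an upper bound on the degrees, we may replace it by $\lfloor9q/10\rfloor$, so that $q\le3\Delta$.
By Lemma~\ref{lem:profile}, condition~\eqref{eq:standing} holds with $\delta=1/400$ when $\Delta$ is large.
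Lemmas~\ref{lem:global} and~\ref{lem:yang} give
\[
\cE(f)\le C\norm{Lf}^2+C\Delta^{-1/24}\cE(f).
\]
For large $\Delta$ the last term is at most $\cE(f)/2$, and Fact~\ref{fact:bochner} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Raising $\Delta$ to $\lfloor q/(1+\gamma)\rfloor$ preserves the hypotheses and gives $q\le3\Delta$.
The constant profile $\Lambda_v=\ee/((1+\gamma/2)\Delta)$ is $(\gamma/3)$-subcritical, with $h\equiv1$.

Fix $v$, and for $w\in N(v)$ put $z_w=\Lambda_w|N(v)\cap N[w]|$.
The bound on the edges in $N(v)$ gives $\sum_wz_w\le\ee+\ee\gamma\Delta$.
Take $m=1$, $B=\{w:z_w\le2\}$ and $\varphi\equiv\omega\equiv1$.
Then $y_w\le z_w$, so this is a certificate.
Since $1-z_w/2<0$ outside $B$, its value is at least
\[
\frac1\ee\Bigl[2(q-\deg v)+\sum_{w\in N(v)}\Bigl(1-\frac{z_w}2\Bigr)\Bigr]
\ge\frac{(1+2\gamma-\ee\gamma/2)\Delta}\ee-\frac12.
\]
For large $\Delta$ this exceeds $1/\Lambda_v$.
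So~\eqref{eq:standing} holds with $\delta=\gamma/3$, and we finish as above.
\end{proof}

\section{The hard-core model below a subcritical profile}\label{sec:hardcore}

We deduce Lemma~\ref{lem:gap} from a covariance bound, which is then proved in the two subsections.

\begin{lemma}\label{lem:cov}
For the models in Lemma~\ref{lem:gap}, the covariance matrix of $(\one_{u\in I})_u$ is at most $C_1\diag(\pi)$ in the positive semidefinite order, where $C_1$ depends only on $\delta$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
This is the argument of~\cite{CFYZ21,CE22}.
Give the elements of $I\sim\nu$ independent uniform labels in $[0,1]$, and let $J_t$ be the set of elements whose label exceeds $t$.
Given $J_t$, the set $I\setminus J_t$ is a hard-core model with activities $tx$ on the vertices outside $N[J_t]$.
Denote its marginals by $\pi^t_u$, and let $\mathcal V(t)=\E\Var(g\mid J_t)$, so that $\mathcal V(1)=\Var_\nu(g)$.

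As $t$ decreases, $u$ joins $J_t$ at rate $\pi_u^t/t$.
When it does, the martingale $\E[g\mid J_t]$ jumps by $\Cov(g,\one_{u\in I}\mid J_t)/\pi^t_u$.
Hence
\[
\mathcal V'(t)=\frac1t\,\E\sum_u\frac{\Cov(g,\one_{u\in I}\mid J_t)^2}{\pi_u^t}\le\frac{C_1}t\mathcal V(t),
\]
by Lemma~\ref{lem:cov} and Cauchy--Schwarz.
Thus $\Var_\nu(g)\le t^{-C_1}\mathcal V(t)$.

At $t=\delta/2$, the activities in each neighborhood sum to at most $1/2$.
Couple two copies of the birth--death process that differ at one vertex.
The discrepancy disappears at rate at least $1$, and new ones appear at rate at most $1/2$.
By path coupling~\cite{BD97} the gap is at least $1/2$.
Therefore $\mathcal V(\delta/2)\le2\E\sum_{u\in I\setminus J_{\delta/2}}(\partial_ug)^2\le2\cH(g)$.
\end{proof}

\subsection{Weights on directed edges}

\begin{lemma}\label{lem:weights}
If $\Lambda$ is $\delta$-subcritical, there are $\xi_v>0$ for $v\in V$ and $\chi(v,u)\ge0$ for $u\in N(v)$ such that $\sum_{u\in N(v)}\chi(v,u)\le C\xi_v$ and
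\begin{equation}\label{eq:chi}
\sqrt{\chi(v,u)}\ge\sqrt{\Lambda_u\xi_u}+\Bigl(\frac{\Lambda_u}\ee\sum_{w\in N(u)\setminus N[v]}\chi(u,w)\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
On functions of directed edges, define
\[
M\chi(v,u)=\frac{\Lambda_u}\ee\sum_{w\in N(u)\setminus N[v]}\chi(u,w),\qquad
\norm\chi_*^2=\sum_{(v,u)}\frac{h_u}{h_v}\chi(v,u)^2.
\]
For fixed $u$, the vector $\bigl(M\chi(v,u)/\sqrt{h_v}\bigr)_v$ is the image of $\bigl(\sqrt{h_w}\chi(u,w)\bigr)_w$ under $(\Lambda_u/\ee)K_u$.
This matrix has norm at most $(1-\delta)/h_u$, so
\[
\sum_v\frac{h_u}{h_v}M\chi(v,u)^2\le(1-\delta)^2\sum_w\frac{h_w}{h_u}\chi(u,w)^2.
\]
Summing over $u$ gives $\norm{M\chi}_*\le(1-\delta)\norm\chi_*$.
Hence, for each $\xi\ge0$, the equation
\[
\chi(v,u)=(1+1/\delta)\Lambda_u\xi_u+(1+\delta)M\chi(v,u)
\]
has a nonnegative solution given by a Neumann series.
It satisfies~\eqref{eq:chi}, because $(s+t)^2\le(1+1/\delta)s^2+(1+\delta)t^2$.

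The map $\xi\mapsto A\xi=\bigl(\sum_u\chi(v,u)\bigr)_v$ is linear with nonnegative entries.
Since $h$ is bounded and $\Lambda_u\le1/(\delta\Delta)$,
\[
\norm{A\xi}_2^2\le\Delta\sum_{(v,u)}\chi(v,u)^2\le C\Delta\sum_{(v,u)}\Lambda_u^2\xi_u^2\le C_2^2\norm\xi_2^2
\]
for some $C_2=C_2(\delta)>0$.
The vector $\xi=\sum_{k\ge0}(A/2C_2)^k\one$ is positive and satisfies $A\xi\le2C_2\xi$.
\end{proof}

\subsection{The recursion: Proof of Lemma~\ref{lem:cov}}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
Fix activities $0<x_u\le\Lambda_u$.
For $U\subseteq V$, let $Z(U)$ be the partition function of $G[U]$, and let $\pi^U\in\mathbb R^V$ be its vector of marginals, extended by zero.
For $v\notin U$ put
\[
\Phi(U,v)=\sum_w\sqrt{\xi_w}\,\bigl|\pi^U_w-\pi_w^{U\setminus N(v)}\bigr|,\qquad
T(U,v)=\log\frac{Z(U)}{Z(U\setminus N(v))}.
\]
We prove by induction on $|U|$ that
\begin{equation}\label{eq:potential}
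\Phi(U,v)^2\le T(U,v)\sum_{u\in U\cap N(v)}\chi(v,u).
\end{equation}
Let $S=U\cap N(v)$.
Both sides vanish if $S$ is empty.
Otherwise pick $u\in S$, and set
\[
p=\pi^U_u,\qquad U_1=U-u,\qquad U_2=U\setminus(S\cap N[u]).
\]
Then $U_1\setminus N(v)=U_2\setminus N(v)=U\setminus N(v)$ and $U_2\setminus N(u)=U\setminus N[u]$.
Moreover, $U_2\cap N(u)\subseteq N(u)\setminus N[v]$, which is where triangles help.
Conditioning on whether $u$ is occupied gives $\pi^U=(1-p)\pi^{U_1}+p(\one_u+\pi^{U\setminus N[u]})$.
We compare $\pi^{U\setminus N[u]}$ with $\pi^{U\setminus N(v)}$ by way of $\pi^{U_2}$, and obtain
\begin{equation}\label{eq:recursion}
\Phi(U,v)\le(1-p)\Phi(U_1,v)+p\,\Phi(U_2,v)+p\bigl(\sqrt{\xi_u}+\Phi(U_2,u)\bigr).
\end{equation}

Since $U_2\subseteq U_1$, we have $T(U_2,v)\le T(U_1,v)=T(U,v)+\log(1-p)\le T(U,v)-p$.
By induction, the first two terms of~\eqref{eq:recursion} sum to at most
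\[
\Bigl((T(U,v)-p)\sum_{w\in S-u}\chi(v,w)\Bigr)^{1/2}.
\]
Next, $p=x_uZ(U\setminus N[u])/Z(U)\le\Lambda_u\ee^{-T(U_2,u)}$.
Thus $p\le\Lambda_u$ and $pT(U_2,u)\le\Lambda_u/\ee$.
By induction and~\eqref{eq:chi}, the last term of~\eqref{eq:recursion} is at most $\sqrt{p\,\chi(v,u)}$.
Cauchy--Schwarz now gives~\eqref{eq:potential}.

As $T(U,v)\le\sum_{u\in S}x_u\le1/\delta$, we conclude that $\Phi(U,v)\le C\sqrt{\xi_v}$.
For the model on $G[U]$, let $\Psi(v,w)=\nu(w\in I\mid v\in I)-\nu(w\in I\mid v\notin I)$.
Then
\[
\sum_w|\Psi(v,w)|\sqrt{\xi_w}=\sqrt{\xi_v}+\Phi(U-v,v)\le C_1\sqrt{\xi_v},
\]
so $\Psi$ has spectral radius at most $C_1$.
The covariance matrix equals $\diag(\pi_v(1-\pi_v))\Psi$, and the lemma follows.
\end{proof}

\section{Local uniformity}\label{sec:uniform}

Assume~\eqref{eq:standing}.
We first modify the lift of~\cite{Yan26} so that only part of a color class is hidden.
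We then prove an inequality for hard-core partition functions, and combine the two to obtain Lemma~\ref{lem:uniform}.

\subsection{Partial lifts}

Fix a color $c$.
For each $v$, let $t_v\in[0,1]$ be a function of $|A_v(\sigma)|$.
Sample $\sigma\sim\mu$, and put each vertex $v$ of color $c$ into a set $I$ independently with probability $t_v(\sigma)$.
For $v\in I$, choose a \emph{ghost color} $\eta_v$ independently and uniformly from $A_v(\sigma)\setminus\{c\}$.
For $v\notin I$, let $\eta_v=\sigma_v$.
The \emph{background} $\eta$ is a proper coloring, and it may still use $c$.

The set $I$ is an independent subset of
\[
U(\eta)=\{v:\ \eta\text{ does not use $c$ on }N[v]\}.
\]
Conversely, take any $\eta\in\Omega$ and any independent $I\subseteq U(\eta)$.
Recoloring $I$ with $c$ gives a proper coloring $\sigma(\eta,I)$.
We write $f_\eta(I)=f(\sigma(\eta,I))$.
Let $\nu_\eta$ be the hard-core model on $U(\eta)$ with activities
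\[
x_v(\eta)=\frac{t_v(\eta)}{|A_v(\eta)|-1},
\]
and let $H_\eta$ and $\cH_\eta$ be its operator and Dirichlet form.
The dependence on $c$ is suppressed.
Under a sum over $c$, each expectation refers to the lift of that color.

\begin{lemma}\label{lem:lift}
Given $\eta$, the set $I$ has law $\nu_\eta$.
Moreover, $\sum_c\E\,\cH_\eta(f_\eta)\le3\cE(f)$ for all $f$.
\end{lemma}

\begin{proof}
A vertex with $\sigma_v=c$ has no neighbor in $I$, so $A_v(\sigma)=A_v(\eta)$.
The probability of $(\eta,I)$ is therefore
\begin{equation}\label{eq:liftlaw}
\frac1{|\Omega|}\prod_{v\in I}x_v(\eta)\prod_{v:\,\eta_v=c}(1-t_v(\eta)).
\end{equation}
This proves the first claim.
For $v\in I$ we have $\partial_vf_\eta=f(\sigma)-f(\sigma^{v\gets\eta_v})$.
So the sum in the second claim is at most $\sum_v\E[|\nabla_vf|^2/(|A_v|-1)]$.
Now use~\eqref{eq:grad} and $|A_v|\ge3$.
\end{proof}

\subsection{Partition functions and marginals}

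\begin{lemma}\label{lem:logZ}
Consider a hard-core model on any finite graph.
Let $\omega$ be a positive vector, and put $d_u=\sum_{w\in N[u]}\omega_w/\omega_u$.
Then $\log Z\le\sum_u\pi_u\,\ell(x_ud_u)$.
\end{lemma}

\begin{proof}
Write $y_u=x_ud_u$.
We first prove a weighted form of Ginibre's inequality: for every real vector $a$,
\begin{equation}\label{eq:ginibre}
\Var_\nu\Bigl(\sum_{u\in I}a_u\Bigr)\ge\sum_u\frac{a_u^2\pi_u}{1+y_u}.
\end{equation}
Let $X_u=\one_{u\in I}-x_u\one\{I\cap N[u]=\varnothing\}$.
For every $g$ we have $\E[X_ug]=\E[\one_{u\in I}\partial_ug]$.
It follows that $\E X_u=0$, that $\E[X_u\one_{w\in I}]=\pi_u\one_{u=w}$, and that
\[
\E[X_uX_w]=\pi_u\one_{u=w}+\one_{w\in N[u]}\,x_ux_w\,\nu\bigl(I\cap(N[u]\cup N[w])=\varnothing\bigr).
\]
The last probability is symmetric in $u$ and $w$, and is at most $\pi_u/x_u$.
Let $X=\sum_ub_uX_u$.
Using $2b_ux_ub_wx_w\le b_u^2x_u^2\omega_w/\omega_u+b_w^2x_w^2\omega_u/\omega_w$, we get $\E X^2\le\sum_ub_u^2\pi_u(1+y_u)$.
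The variance in~\eqref{eq:ginibre} is at least $2\sum_ua_ub_u\pi_u-\E X^2$.
Taking $b_u=a_u/(1+y_u)$ proves~\eqref{eq:ginibre}.

Now vary the activities, with $d$ fixed, so that $1+y_u(\tau)=(1+y_u)^\tau$ for $\tau\in(0,1]$.
Write $\ell_u=\ell(y_u(\tau))$.
Then $\tau\frac{d}{d\tau}\log x_u=\ell_u$.
With all quantities evaluated at time $\tau$,
\begin{align*}
\tau\frac d{d\tau}\Bigl(\sum_u\pi_u\ell_u-\log Z\Bigr)
&=\Var\Bigl(\sum_{u\in I}\ell_u\Bigr)+\sum_u\pi_u\ell_u\bigl(y_u\ell'(y_u)-1\bigr)\\
&\ge\sum_u\pi_u\ell_u\Bigl(\frac{\ell_u}{1+y_u}+y_u\ell'(y_u)-1\Bigr)=0.
\end{align*}
The differentiated quantity tends to $0$ as $\tau\to0$, so it is nonnegative at $\tau=1$.
\end{proof}

\subsection{From certificates to available colors: Proof of Lemma~\ref{lem:uniform}}

Fix $v$ and a certificate at $v$ of value at least $1/\Lambda_v$.
Put
\[
\beta=(1+m)\ee^{-m}\le1,\qquad a_0=\beta(q-\deg v),\qquad\gamma_w=\ee^{-m}\varphi_w\bigl(1+m-\ell(y_w)\bigr)\ge0,
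\]
so that the value is $a_0+\sum_{w\in B}\gamma_w$.
Define the random variable
\[
S_v=|A_v|-a_0-\sum_{w\in B}\gamma_ws_w.
\]

\begin{lemma}\label{lem:slack}
For every $g$, we have $\E[S_vg^2]\ge-C\Delta^{3/4}(\norm g^2+\cE(g))$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
Let $a=1/\Lambda_v\in[\delta\Delta,q]$.
Let $\bar D$ be the average of the $D_w$, $w\in B$, with weights $\gamma_w$, and let $\bar D=0$ if all these weights vanish.
On the event $D_v>0$ we have $|A_v|=1+a(1-D_v)$.
Since $\sum_w\gamma_w\ge(a-a_0)_+$, on this event
\[
S_v\le1+a(1-D_v)-a_0-(a-a_0)_+(1-\bar D)\le1-aD_v+(a-a_0)_+\bar D.
\]
Here $(1-a_0/a)_+\le1-a_0/q\le1-\delta/\ee^2$.

The function $D_v$ changes only when a neighbor of $v$ is recolored, and then by at most $\Lambda_v$.
Hence $\cE(D_vg)\le2\cE(g)+C\norm g^2$.
Apply Lemma~\ref{lem:slack} to $D_vg$ and divide by $a$.
This gives
\[
\E[D_v^3g^2]\le(1-\delta/\ee^2)\,\E[D_v^2\bar Dg^2]+C\Delta^{-1/4}\bigl(\norm g^2+\cE(g)\bigr).
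\]
For the given $g$, choose $v$ to maximize the left-hand side.
Since $3D_v^2D_w\le2D_v^3+D_w^3$, we then have $\E[D_v^2\bar Dg^2]\le\E[D_v^3g^2]$.
It follows that
\[
\max_v\E[D_v^3g^2]\le C\Delta^{-1/4}\bigl(\norm g^2+\cE(g)\bigr).
\]
H\"older's inequality $\E[D_vg^2]\le\E[D_v^3g^2]^{1/3}\norm g^{4/3}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slack}]
For each color $c$, use the lift with $t_w=\varphi_ws_w$ for $w\in B$ and $t_w=0$ otherwise.
Then $\nu_\eta$ lives on a subset of $B$, and $x_w(\eta)\le\varphi_w\Lambda_w$.
Define
\[
X_c=\one\{c\in A_v(\sigma)\}+\beta\,\bigl|\{w\in N(v):\eta_w=c\}\bigr|+\ee^{-m}\sum_{w\in I}\ell(y_w)\ge0.
\]
Every neighbor of $v$ has exactly one color, so
\begin{equation}\label{eq:sumcolors}
\sum_c\E[X_c\mid\sigma]=|A_v|+\beta\deg v-\sum_{w\in B}\gamma_ws_w=S_v+\beta q.
\end{equation}

Let $M=\Delta^{1/4}$ and $X_c'=\min\{X_c,M\}$.
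We claim that $\E[X_c'\mid\eta]\ge\beta-C/M$.
If $\eta$ uses $c$ on $N(v)$, then $X'_c\ge\beta$.
Otherwise $c\in A_v(\sigma)$ exactly when $I=\varnothing$.
By convexity and Lemma~\ref{lem:logZ}, this event has conditional probability
\[
\frac1Z\ge\ee^{-m}(1+m-\log Z)\ge\beta-\ee^{-m}\sum_w\pi_w\ell(y_w).
\]
Hence $\E[X_c\mid\eta]\ge\beta$.
In this case also $X_c\le1+|I|$, and $\E[|I|^2\mid\eta]\le\sum_wx_w+(\sum_wx_w)^2\le C$.
Since $X_c-X_c'\le X_c^2/M$, the claim follows.

Let $\bar g$ be the mean of $g_\eta$ under $\nu_\eta$.
By Cauchy--Schwarz and Lemma~\ref{lem:gap},
\[
\bigl|\Cov_{\nu_\eta}(g_\eta^2,X_c')\bigr|\le M\,\E_{\nu_\eta}|g_\eta^2-\bar g^2|\le2M\norm{g_\eta}_{\nu_\eta}\bigl(\cH_\eta(g_\eta)/\theta\bigr)^{1/2}.
\]
Averaging over $\eta$ gives
\[
\E[X_cg^2]\ge(\beta-C/M)\norm g^2-CM\norm g\bigl(\E\,\cH_\eta(g_\eta)\bigr)^{1/2}.
\]
Sum over $c$, and use~\eqref{eq:sumcolors}, Lemma~\ref{lem:lift} and Cauchy--Schwarz.
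We obtain
\[
\E[S_vg^2]\ge-\frac{Cq}M\norm g^2-CM\sqrt q\,\norm g\,\cE(g)^{1/2},
\]
which is the required bound.
\end{proof}

\section{The global comparison}\label{sec:global}

We continue to assume~\eqref{eq:standing}, and prove Lemma~\ref{lem:global}.
Smoothing by resolvents, the split into mean and variance terms, and the estimate of Section~\ref{sec:background} are adapted from~\cite[Sections 6 and 7]{Yan26}.
We must also account for the frozen vertices.
For this reason we work on the lifted space throughout.

For each color, use the lift with $t_v=s_v$.
The hidden activities are then
\[
x_v(\eta)=\min\Bigl\{\frac1{|A_v(\eta)|-1},\,\Lambda_v\Bigr\},
\]
so Lemma~\ref{lem:gap} applies to \emph{every} background.
Fix $f$, and set
\[
a=5/\theta,\qquad R_\eta=(\Id+aH_\eta)^{-1},\qquad\psi(\eta,\cdot)=\psi_\eta=f_\eta-R_\eta f_\eta.
\]
On the lifted space of color $c$, define
\[
Y_c=\sum_{v\in I}Q_vf(\sigma)+\sum_{v:\,\sigma_v\ne c}s_v(\sigma)\,Q_{v,c}f(\sigma).
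\]
Let $\Var_v$ denote the variance over the ghost color $\eta_v$, with $\sigma$, $I$ and the other ghost colors fixed.
Put
\[
\cB=\sum_v\E\bigl[D_vp_v|\nabla_vf|^2\bigr],\qquad
\cW=\sum_c\sum_v\E\bigl[\one_{v\in I}\Var_v\psi(\eta,I-v)\bigr].
\]
We derive Lemma~\ref{lem:global} from the following three estimates, and prove them afterwards.

\begin{lemma}\label{lem:B}
$\cB\le C\Delta^{-1/12}\cN(f)$.
\end{lemma}

\begin{lemma}\label{lem:Y}
$\sum_c\E Y_c^2\le\sum_c\norm{L_cf}^2+C\sqrt{\cE(f)\cB}+\cB$.
\end{lemma}

\begin{lemma}\label{lem:W}
$\cW\le C\Delta^{-1}\cN(f)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:global}]
Fix $c$.
For $v\in I$, let $\bar f_v$ be the average of $f(\sigma^{v\gets b})$ over $b\in A_v(\sigma)\setminus\{c\}$, and put
\[
\alpha_v=f(\sigma)-\bar f_v,\qquad\zeta_v=f(\sigma^{v\gets\eta_v})-\bar f_v.
\]
Then $Q_vf=(1-p_v)\alpha_v$ and $\partial_vf_\eta=\alpha_v-\zeta_v$.
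The variable $\zeta_v$ has mean zero over the ghost color $\eta_v$.
Lemma~\ref{lem:lift} therefore gives
\begin{equation}\label{eq:alphazeta}
\sum_{c,v}\E\bigl[\one_{v\in I}(\alpha_v^2+\zeta_v^2)\bigr]\le3\cE(f).
\end{equation}

A vertex contributes to the second sum in $Y_c$ only if $\sigma_v\ne c$ and $c\in A_v(\sigma)$.
Equivalently, $v\in U(\eta)$ and $I\cap N[v]=\varnothing$.
On this event $s_vp_v=x_v(1-p_v)$.
By~\eqref{eq:liftlaw}, the factor $x_v$ converts the probability of $(\eta,I)$ into that of $(\eta,I+v)$.
Hence
\begin{align*}
\E[\psi Y_c]&=\sum_v\E\bigl[\one_{v\in I}(1-p_v)\bigl(\alpha_v\psi(\eta,I)+(\zeta_v-\alpha_v)\psi(\eta,I-v)\bigr)\bigr]\\
&=\sum_v\E\bigl[\one_{v\in I}(1-p_v)\bigl(\alpha_v^2-\alpha_v\,\partial_v(R_\eta f_\eta)+\zeta_v\psi(\eta,I-v)\bigr)\bigr].
\end{align*}
We sum over $c$ and treat the terms in turn.

The terms with $\alpha_v^2$ add up to
\[
\sum_v\E\Bigl[\frac{s_v(Q_vf)^2}{1-p_v}\Bigr]\ge\cE(f)-\cB.
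\]
By~\eqref{eq:resolvent} and Lemma~\ref{lem:lift}, we have $\sum_c\E\,\cH_\eta(R_\eta f_\eta)\le3\cE(f)/36$.
Together with~\eqref{eq:alphazeta}, this bounds the sum of the middle terms in absolute value by $\cE(f)/2$.
In the last terms we may center $\psi(\eta,I-v)$ over $\eta_v$, so their sum is at most $\sqrt{3\cE(f)\cW}$ in absolute value.
Finally, $\sum_c\E\psi^2\le3a\cE(f)$ by~\eqref{eq:resolvent}.
Altogether,
\[
\tfrac12\cE(f)-\cB\le\Bigl(3a\cE(f)\sum_c\E Y_c^2\Bigr)^{1/2}+\sqrt{3\cE(f)\cW}
\le\tfrac14\cE(f)+6a\sum_c\E Y_c^2+6\cW.
\]
Substituting Lemmas~\ref{lem:B}--\ref{lem:W} finishes the proof.
\end{proof}

\subsection{The frozen vertices}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
Let $g_v=|\nabla_vf|/\sqrt q$.
Since $1/q\le p_v\le C/q$, we have $\cB\le C\sum_v\E[D_vg_v^2]$ and $\sum_v\norm{g_v}^2\le2\cE(f)$.
By Lemma~\ref{lem:uniform}, it suffices to show that $\sum_v\cE(g_v)\le C\cN(f)$.

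Let $u\ne v$, $b\in A_u(\sigma)$ and $\tau=\sigma^{u\gets b}$.
Then
\[
(g_v(\tau)-g_v(\sigma))^2\le|\nabla_vf(\tau)-\nabla_vf(\sigma)|^2/q.
\]
The coordinates in $A_v(\sigma)\cap A_v(\tau)$ give mixed differences of the kind counted by $\Theta_{uv}$.
Other coordinates contribute only if $u\in N(v)$.
They are coordinate $b$ of $\nabla_vf(\sigma)$ and coordinate $\sigma_u$ of $\nabla_vf(\tau)$, and swapping $\sigma$ and $\tau$ exchanges the two.
By~\eqref{eq:grad},
\[
\norm{Q_ug_v}^2\le\tfrac12\Theta_{uv}(f)+\one_{u\in N(v)}\frac{\norm{g_v}^2}{q-\Delta}.
\]
Also $\norm{Q_vg_v}\le\norm{g_v}$.
Sum over $u$ and $v$, and apply Lemma~\ref{lem:yang}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Y}]
Write $L_c=L_c'+L_c''$, where $L_c'=\sum_vs_vQ_{v,c}$ and $L_c''=\sum_vD_vQ_{v,c}$.
Given $\sigma$, the variable $Y_c$ has mean $L_c'f(\sigma)$ and variance $\sum_{v:\sigma_v=c}s_vD_v(Q_vf)^2$.
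Hence
\[
\sum_c\E Y_c^2\le\sum_c\norm{L_c'f}^2+\cB\le\sum_c\norm{L_cf}^2-2\sum_c\ip{L_c'f}{L_c''f}+\cB.
\]
Expand the inner product over pairs $(u,v)$.
Recall that $s_u$ depends only on the colors in $N(u)$.
If $u\notin N(v)$, including $u=v$, then $s_uQ_{u,c}$ and $D_vQ_{v,c}$ are commuting positive semidefinite operators.
Their term is therefore nonnegative.

If $u\in N(v)$, the product $(Q_{u,c}f)(Q_{v,c}f)$ vanishes unless $c\in A_u\cap A_v$, and then $c\notin\{\sigma_u,\sigma_v\}$.
So
\[
\sum_c\bigl|s_u(Q_{u,c}f)\,D_v(Q_{v,c}f)\bigr|\le\frac{\bigl(p_u|\nabla_uf|^2\bigr)^{1/2}\bigl(D_vp_v|\nabla_vf|^2\bigr)^{1/2}}{q-\Delta}.
\]
By Cauchy--Schwarz, the adjacent pairs contribute at most $\frac\Delta{q-\Delta}\sqrt{2\cE(f)\cB}$ in absolute value.
\end{proof}

\subsection{Background recolorings}\label{sec:background}

\begin{proof}[Proof of Lemma~\ref{lem:W}]
For $v\in U(\eta)$, let $\eta'=\eta^{v\gets b}$, where $b$ is uniform on $A_v(\eta)\setminus\{c\}$.
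Then $U(\eta')=U(\eta)$.
Bound $\Var_v$ by the mean squared difference from an independent copy.
Then use~\eqref{eq:liftlaw} to replace $I-v$ by $I$, at the cost of a factor $x_v\le C/\Delta$.
This gives
\begin{equation}\label{eq:W}
\cW\le\frac C\Delta\sum_{c,v}\E\bigl[\one_{v\in U(\eta)}\norm{\psi_{\eta'}-\psi_\eta}_{\nu_\eta}^2\bigr].
\end{equation}

The activities of $\eta$ and $\eta'$ differ only on $N(v)$, and there by factors of at most $1+C/\Delta$.
So $\nu_{\eta'}/\nu_\eta\in[1/C,C]$.
Consequently the two models have comparable norms and comparable Dirichlet forms.
The resolvent identity gives
\[
\psi_{\eta'}-\psi_\eta=(\Id-R_{\eta'})(f_{\eta'}-f_\eta)+aR_{\eta'}(H_{\eta'}-H_\eta)R_\eta f_\eta.
\]
By~\eqref{eq:resolvent},
\begin{equation}\label{eq:twoparts}
\norm{\psi_{\eta'}-\psi_\eta}_{\nu_\eta}^2\le C\cH_\eta(f_{\eta'}-f_\eta)+C\norm{(H_{\eta'}-H_\eta)R_\eta f_\eta}_{\nu_\eta}^2.
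\end{equation}

Consider the second term.
The operators $H_{\eta'}$ and $H_\eta$ differ only in the birth rates at vertices $u\in N(v)$, each by at most $Cx_u/\Delta$.
Since $\sum_{u\in N(v)}x_u\le C$, Cauchy--Schwarz gives
\[
\norm{(H_{\eta'}-H_\eta)g}_{\nu_\eta}^2\le\frac C{\Delta^2}\sum_{u\in N(v)}\E_{\nu_\eta}\bigl[\one_{u\in I}(\partial_ug)^2\bigr].
\]
Take $g=R_\eta f_\eta$, and sum over $v$ and $c$.
By~\eqref{eq:resolvent} and Lemma~\ref{lem:lift}, the total is at most $C\cE(f)/\Delta$.

For the first term of~\eqref{eq:twoparts}, let $k=f_{\eta'}-f_\eta$ and expand $\cH_\eta(k)=\sum_u\E_{\nu_\eta}[\one_{u\in I}(\partial_uk)^2]$.
Note that $k(I)=0$ whenever $v\in I$.
For $u=v$ we have $\partial_vk=f(\sigma^{v\gets\eta_v})-f(\sigma^{v\gets b})$.
By~\eqref{eq:alphazeta}, these terms total at most $6\cE(f)$.

For $u\ne v$, only the event $u\in I$, $v\notin I$ contributes.
On it $c=\sigma_u$, and
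\[
\partial_uk=f(\sigma^{v\gets b})-f(\sigma)-f(\sigma^{u\gets\eta_u,\,v\gets b})+f(\sigma^{u\gets\eta_u}).
\]
All four colorings are proper, being of the form $\sigma(\cdot,\cdot)$.
Given $\sigma$, each value of $(\eta_u,b)$ occurs together with this event with probability at most $(q-\Delta-1)^{-2}\le Cp_up_v$.
These terms therefore total at most $C\Theta(f)$.
Now~\eqref{eq:W} and Lemma~\ref{lem:yang} give the claim.
\end{proof}

\section{Constructing the profile}\label{sec:profile}

It remains to prove Lemma~\ref{lem:profile}, so let $q\ge10\Delta/9$.
We consider profiles $\Lambda_v=\lambda_v/\Delta$ with $0<\lambda_v\le9$, and weights
\[
h_v=h(\lambda_v),\qquad\text{where}\quad h(\lambda)=1+\frac{(\lambda^2-28)_+}{52}.
\]

\begin{lemma}\label{lem:improve}
If $\lambda_vh_v\rho_v(h)>2.71\Delta$, then $v$ has a certificate of value at least $1.001\Delta/\lambda_v$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
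Start with $\lambda_v=9$ for all $v$.
This profile is certified, by taking $m=0$ and $B=\varnothing$.
As long as some $v$ satisfies the hypothesis of Lemma~\ref{lem:improve}, divide $\lambda_v$ by $1.001$ and update $h_v$.
The profile stays certified: the lemma provides a certificate at $v$, and the other certificates lose no value.
Since $\rho_v(h)\le\Delta$, a vertex with $\lambda_v\le2.71$ is never updated, so the process stops.
At the end $\Lambda_vh_v\rho_v(h)\le2.71<\frac{399}{400}\ee$ for all $v$.
Also $\Lambda_v\le9/\Delta$ and $1\le h_v\le3$.
\end{proof}

\subsection{Certificates from eigenvectors: Proof of Lemma~\ref{lem:improve}}

We need two elementary inequalities, which are proved in the next subsection.
Define
\[
\Gamma(z)=\begin{cases}\dfrac43-\dfrac{2z}{4+z},&0\le z\le3,\\[2ex]\dfrac{10}{7z},&z\ge3.\end{cases}
\]
The two formulas agree at $z=3$.

\begin{lemma}\label{lem:ell}
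For $0\le y\le3$, we have $\ell(y)\le1+2y/(4+y)$.
\end{lemma}

\begin{lemma}\label{lem:pointwise}
Let $r,\lambda>0$, $0<\omega<1/h(\lambda)$ and $z=r\lambda(1-h(\lambda)\omega)/\omega$.
Then
\[
\Gamma(z)\ge\tfrac43\bigl(\omega-r^2(1-\omega)\bigr).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:improve}]
Put $\lambda=\lambda_v$ and $r=2.71/(\lambda h(\lambda))$, so that $r\Delta<\rho_v(h)$.
Take a nonnegative eigenvector of $K_v$ for the eigenvalue $\rho_v(h)$, and divide its entry at $w$ by $\sqrt{h_w}$.
Scale the resulting vector $\omega$ so that $\sum_{w\in N(v)}\omega_w=r\Delta$.
The eigenvalue equation reads $\sum_{u\in N(v)\setminus N[w]}\omega_u=\rho_v(h)h_w\omega_w$.
Therefore
\begin{equation}\label{eq:eigen}
\sum_{u\in N(v)\cap N[w]}\omega_u\le r\Delta(1-h_w\omega_w).
\end{equation}
Let $B=\{w:\omega_w>0\}$.
For $w\in B$ the left-hand side of~\eqref{eq:eigen} is positive, so $h_w\omega_w<1$.
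Set
\[
m=\frac43,\qquad z_w=\frac{r\lambda_w(1-h_w\omega_w)}{\omega_w},\qquad\varphi_w=\min\Bigl\{1,\frac3{z_w}\Bigr\}.
\]
By~\eqref{eq:eigen}, $y_w\le\min\{z_w,3\}$.
By Lemma~\ref{lem:ell}, these data form a certificate, and $\varphi_w(1+m-\ell(y_w))\ge\Gamma(z_w)$.
Lemma~\ref{lem:pointwise} and $|B|\le\Delta$ give
\[
\sum_{w\in B}\Gamma(z_w)\ge\tfrac43(r-r^2+r^3)\Delta.
\]
We have $q-\deg v\ge\Delta/9$ and $\frac43\ee^{-4/3}>0.3514$.
So the value of the certificate is at least $\Delta\,\mathrm{val}(r)$, where
\[
\mathrm{val}(r)=0.3514\Bigl(\frac7{36}+r-r^2+r^3\Bigr).
\]
We check that $\lambda\,\mathrm{val}(r)\ge1.001$.

Suppose first that $\lambda^2\le28$.
Then $r=2.71/\lambda>1/2$.
From the identity
\[
r-r^2+r^3=1.07r-0.196+(r-0.7)^2(r+0.4)
\]
we get $\frac7{36}+r-r^2+r^3\ge1.07r-0.0016\ge1.066r$.
Hence $\lambda\,\mathrm{val}(r)\ge0.3514\cdot1.066\cdot2.71>1.01$.

Suppose now that $\sqrt{28}<\lambda\le9$.
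Then $r=140.92/(\lambda(\lambda^2+24))>0.149$, and so $(r-\frac13)^3>-0.0063$.
From the identity
\[
r-r^2+r^3=\Bigl(r-\frac13\Bigr)^3+\frac{2r}3+\frac1{27}
\]
we get $\mathrm{val}(r)\ge0.3514(0.225+2r/3)$.
Hence
\[
\lambda\,\mathrm{val}(r)\ge0.079\lambda+\frac{33}{\lambda^2+24}.
\]
The right-hand side is convex for $\lambda\ge\sqrt8$.
At $\lambda=7.4$ it exceeds $1.0035$, and its derivative lies in $(0,0.0003)$.
It therefore exceeds $1.0035-2.2\cdot0.0003>1.001$ on the whole range.
\end{proof}

\subsection{Two elementary inequalities}

\begin{proof}[Proof of Lemma~\ref{lem:ell}]
The claim is that
\[
\frac{y(4+3y)}{(1+y)(4+y)}-\log(1+y)\ge0\qquad(0\le y\le3).
\]
This function has derivative $y^2(2-y)/((1+y)^2(4+y)^2)$, so it first increases and then decreases.
It vanishes at $0$, and at $3$ it equals $39/28-\log4>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pointwise}]
Write $h=h(\lambda)$ and $g=h\omega\in(0,1)$.
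Since $g(1-g)^2$ is at most both $(1-g)/4$ and $4/27$,
\[
\lambda^2g(1-g)^2\le7(1-g)+\tfrac4{27}(\lambda^2-28)_+\le\tfrac{208}{27}(h-g).
\]
As $(h-g)/g=(1-\omega)/\omega$, this says that $z^2\le\frac{208}{27}r^2(1-\omega)/\omega^3$.
By the inequality of arithmetic and geometric means,
\[
\frac5{7z}+\frac5{7z}+\frac43r^2(1-\omega)\ge3\Bigl(\frac{100}{147}\cdot\frac{27}{208}\Bigr)^{1/3}\omega\ge\frac43\omega,
\]
where the last step uses $2700/30576>0.088>(4/9)^3$.
This proves the lemma for $z\ge3$.

For $z\le3$, fix $r$ and $\lambda$, and put $b=r\lambda$, $d=(h-1)b$ and $k=\frac43(1+r^2)$.
Then $\omega=b/(b+d+z)$, and the claim becomes $2z/(4+z)\le k(d+z)/(b+d+z)$.
Equivalently,
\[
\Pi(z):=(k-2)z(z+d)+(4k-2b)z+4kd\ge0.
\]
Clearly $\Pi(0)\ge0$, and $\Pi(3)\ge0$ by the case already proved.
If $k\le2$, then $\Pi$ is concave and we are done.

If $k>2$, drop the first term of $\Pi$.
What remains is linear in $z$ and nonnegative at $0$.
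Since $k\ge8r/3$ and $k>2$, its value at $3$ is
\[
12k-6b+4kd\ge r\bigl(32-6\lambda+8\lambda(h(\lambda)-1)\bigr).
\]
The bracket is nonnegative for $\lambda\le16/3$.
For $\lambda\ge16/3$ its derivative is $(6\lambda^2-56)/13-6>0$, so it stays nonnegative.
\end{proof}

\end{document}
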